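\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Cs}{\overline{\mathbb{C}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\spec}{sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Example}[theorem]{Example}
\newenvironment{example}{\begin{Example}\rm}{\end{Example}}
\numberwithin{equation}{section}

\title[Toeplitz matrices with non-rational symbols]{An equilibrium problem for
Toeplitz matrices with non-rational symbols, and Widom's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The limiting eigenvalue distribution of Toeplitz matrices with a banded or
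rational symbol is known to be a component of the minimizer of a vector
equilibrium problem. We extend this equilibrium problem to every symbol that is
analytic in some annulus. In general the minimizer has infinitely many
components. Its central component is the only possible limit of the eigenvalue
counting measures, and it is their limit whenever the symbol is meromorphic in
the punctured plane. For piecewise continuous symbols that have no analytic
continuation and whose range has zero area, the only possible limit is the
canonical distribution. We show that this limit can fail to exist, even for a
$C^\infty$ symbol. This disproves a conjecture of Widom.
\end{abstract}

\section{Introduction} \label{section1}

Let $a$ be an integrable function on the unit circle $\T$, with Fourier
coefficients $a_k$, $k\in\Z$. It is the symbol of the Toeplitz matrices
\[ T_n(a)=\big(a_{j-k}\big)_{j,k=0}^{n-1}. \]
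Our subject is the behavior for large $n$ of the probability measures
\begin{equation} \label{mu0n}
 \mu_{0,n}=\frac1n\sum_{\lambda\in\spec T_n(a)}\delta_\lambda ,
\end{equation}
in which eigenvalues are repeated according to algebraic multiplicity.

For a Laurent polynomial $a(z)=\sum_{k=-q}^p a_kz^k$, Schmidt and Spitzer
\cite{SS} found the curve $\Gamma_0$ that attracts the eigenvalues, and
Hirschman \cite{Hir} proved that \eqref{mu0n} converges to a measure $\mu_0$ on
it. Duits and Kuijlaars \cite[Theorem 2.3]{DK} placed $\mu_0$ in a vector of
$p+q-1$ measures $\mu_k$, living on curves $\Gamma_k$. They proved that this
vector is the unique minimizer of
\begin{equation} \label{JDK}
 \sum_{k=-q+1}^{p-1}I(\nu_k)-\sum_{k=-q+1}^{p-2}I(\nu_k,\nu_{k+1})
\end{equation}
among measures on these curves with prescribed masses. Here $I$ denotes
logarithmic energy and mutual energy. Delvaux and Duits \cite{DD}, building on
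work of Day \cite{Day}, extended the result to rational symbols. Delvaux
\cite{Del} treated banded block Toeplitz matrices under additional hypotheses.
All these results depend on an algebraic curve and on a closed formula for the
Toeplitz determinants. To our knowledge, no such equilibrium problem was known
for non-rational symbols.

A different behavior is expected for symbols with no analytic continuation. The
eigenvalues are called canonically distributed if \eqref{mu0n} converges to the
image $\sigma$ under $a$ of normalized arc length on $\T$. This is so for real
symbols by Szeg\H{o}'s theorem, and for bounded symbols whose essential range
has no interior and a connected complement by a theorem of Tilli \cite{Til}.
Widom \cite{Wid1,Wid2} proved it for classes of symbols with a singularity. He
conjectured that it holds unless $a$ continues analytically to an annulus
$r<|z|<1$ or $1<|z|<R$; see also \cite{BS,DIK}.

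The next example suggests what the equilibrium problem should look like beyond
rational symbols.

\begin{example} \label{example0}
Let $a(z)={\rm e}^z/z$. For $\lambda\ne0$ the equation $a(z)=\lambda$ has
infinitely many solutions. Order them by modulus,
$|z_0|\le|z_1|\le\cdots$. Then $|z_0|=|z_1|$ exactly for
$\lambda\in(0,{\rm e}]$. For $k\ge1$ the equality $|z_k|=|z_{k+1}|$ holds on the
negative half-line if $k$ is odd, and on the positive half-line if $k$ is even
(see section \ref{section7}). So one expects an infinite chain of measures, each
attracted by its two neighbors.
\end{example}

In this paper we set up and solve such a problem for every symbol that is
analytic in an annulus, with no condition on the growth of the symbol or on the
nature of its singularities. We then determine how its solution is related to
the eigenvalues. The same analysis applies to symbols without continuation. It
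shows that Widom's conjecture names the only possible limit for a wide class of
them, but that the conjecture itself is false.

\section{Statement of results} \label{section2}

\subsection{The sets $\Gamma_k$ and the measures $\mu_k$}

Throughout, $a$ is not constant. Put $a^+(z)=\sum_{k\ge0}a_kz^k$ and
$a^-(z)=\sum_{k<0}a_kz^k$. Let $|z|<r_+$ and $|z|>r_-$ be the largest regions of
this form to which $a^+$ and $a^-$, respectively, continue meromorphically. Thus
$0\le r_-\le1\le r_+\le\infty$, and we write $t_\pm=\log r_\pm$. Let $p$ be the
degree of $a^+$ if $a^+$ is rational, and $p=\infty$ otherwise. Define $q$ from
$a^-$ in the same way.

Since $a_k\to0$, neither $a^+$ nor $a^-$ has a pole on $\T$. So if $r_-<r_+$,
the series $\sum a_kz^k$ converges in an annulus adjacent to $\T$. Replacing
$a(z)$ by $a(\rho z)$, with $\rho>0$ in that annulus, changes
$T_n(z^{-k}(a-\lambda))$ only by a diagonal similarity and a factor $\rho^k$.
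The first of the following two cases therefore covers all symbols with
$r_-<r_+$.
\begin{enumerate}
\item[(A)] $r_-<1<r_+$. Then $a$ is meromorphic in the annulus
 $\mathcal A=\{r_-<|z|<r_+\}$ and has no pole on $\T$.
\item[(B)] $r_-=r_+=1$, the symbol is continuous apart from finitely many jumps,
 and its range has zero area.
\end{enumerate}

Let $\Sigma$ be the closed curve $a(\T)$, with any jumps filled in by line
segments. Let $w=w(\lambda)$ be its winding number around
$\lambda\in\C\setminus\Sigma$. In case (A) we list the solutions of
$a(z)=\lambda$ in $\mathcal A$, with multiplicity, as
\begin{equation} \label{ordering}
 \cdots\le|z_{w-1}|\le|z_w|<1<|z_{w+1}|\le|z_{w+2}|\le\cdots
\end{equation}
and put $h_k(\lambda)=\log|z_k|$. If the list stops on the right, the remaining
$h_k$ with $k>w$ are set equal to $t_+$. If it stops on the left, the remaining
$h_k$ with $k\le w$ are set equal to $t_-$. We will see that $h_k$ extends to a
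continuous map from the Riemann sphere $\Cs$ to $[t_-,t_+]$. In case (B) we put
$h_k\equiv0$. In both cases we define
\begin{equation} \label{defGamma}
 \Gamma_k=\{\lambda\in\Cs\mid h_k(\lambda)=h_{k+1}(\lambda)\}.
\end{equation}

For $\lambda\in\C$ let
\begin{equation} \label{defN}
 N(t,\lambda)=\frac1{2\pi}\int_0^{2\pi}
 \log|a({\rm e}^{t+{\rm i}\theta})-\lambda|\dd\theta+\sum_b\big|t-\log|b|\big|,
\end{equation}
where $b$ runs over the poles of $a$ between $\T$ and $|z|={\rm e}^t$, with
multiplicity. Define
\begin{equation} \label{defu}
 u_k(\lambda)=\inf_t\big(N(t,\lambda)-kt\big),\qquad k\in\Z .
\end{equation}
The infimum is over $t_-<t<t_+$ in case (A). In case (B) only $t=0$ is allowed.

For integers $k$ with $-q\le k\le p$, the function $u_k$ is subharmonic and
$\frac1{2\pi}\Delta u_k$ has mass at most one (Proposition \ref{prop:u}). We
place the missing mass at $\infty$ and call the resulting probability measure
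$\mu_k$. In case (B) every $\mu_k$ equals the canonical measure $\sigma$.

\subsection{The energy functional}

As in \cite{HK}, we work on the sphere. For a signed measure $\tau$ on $\Cs$ of
total mass zero, let $U^\tau(\lambda)=\int\log\chi(\lambda,x)\dd\tau(x)$, where
$\chi$ is the chordal distance. Then $\Delta U^\tau=2\pi\tau$, and $U^\tau$
belongs to the Sobolev space $W^{1,r}(\Cs)$ for $1\le r<2$. We define
\[ I(\tau)=\frac1{2\pi}\int_\C|\nabla U^\tau|^2\dd^2\lambda\ \in[0,\infty], \]
with ${\rm d}^2\lambda$ the area element. This vanishes only for $\tau=0$. For
a difference of two measures of finite energy it is the usual logarithmic
energy.

\begin{definition}
A vector $\vec\nu=(\nu_k)_{-q\le k\le p}$ is admissible if each $\nu_k$ is a
Borel probability measure on $\Gamma_k$. Its energy is
\begin{equation} \label{defJ}
 J(\vec\nu)=\frac12\sum_{-q<k\le p}I(\nu_k-\nu_{k-1}).
\end{equation}
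\end{definition}

Expanding the terms formally gives the interaction in \eqref{JDK}. If $r_-=0$ or
$r_+=\infty$, then \eqref{defJ} is infinite for every admissible vector and has
to be renormalized. Let $L_T$ be the length of $(t_-,t_+)\cap(-T,T)$, and put
\begin{equation} \label{defJren}
 \mathcal J(\vec\nu)=\lim_{T\to\infty}\bigg(\frac1{4\pi}\sum_{-q<k\le p}
 \int_{|h_k|<T}|\nabla U^{\nu_{k-1}-\nu_k}|^2\dd^2\lambda-\frac{L_T}2\bigg).
\end{equation}
If $0<r_-<r_+<\infty$, the cut-off has no effect for large $T$, and
$\mathcal J=J-\frac12\log(r_+/r_-)$.

\begin{theorem} \label{theorem1}
Let $a$ be any symbol satisfying {\rm(A)}.
\begin{enumerate}
\item[\rm(a)] The vector $\vec\mu=(\mu_k)_{-q\le k\le p}$ is admissible.
\item[\rm(b)] For $-q<k<p$ and $\lambda\in\C$ we have
\[ 2u_k(\lambda)\ge u_{k-1}(\lambda)+u_{k+1}(\lambda), \]
with equality if and only if $\lambda\in\Gamma_k$.
\item[\rm(c)] For every admissible $\vec\nu$ the limit \eqref{defJren} exists in
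$[0,\infty]$, and
\begin{equation} \label{identity}
 \mathcal J(\vec\nu)=J(\vec\nu-\vec\mu).
\end{equation}
The vector $\vec\mu$ is the unique minimizer of $\mathcal J$. In particular, if
$0<r_-<r_+<\infty$, then $\vec\mu$ is the unique minimizer of $J$, and
\[ J(\vec\mu)=\frac12\log\frac{r_+}{r_-}. \]
\end{enumerate}
\end{theorem}

Since $u_k$ is a logarithmic potential of $\mu_k$, part (b) gives the
Euler--Lagrange conditions of the problem.

For a Laurent polynomial, our $z_k$ is the root called $z_{q+k}$ in \cite{DK},
and the restriction of $\mu_k$ to $\C$ is the measure found there. A vector that
is admissible in \cite{DK} becomes admissible here once atoms at $\infty$ are
added. By \eqref{identity} and \cite[Section 4]{DK}, the functionals
$\mathcal J$ and \eqref{JDK} differ by a constant on such vectors. So Theorem
\ref{theorem1} contains the theorem of Duits and Kuijlaars, and it shows that
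the masses prescribed there are selected by the minimization. For rational
symbols, the point sources of \cite{DD} appear as atoms of the $\mu_k$ at $a(0)$
and $a(\infty)$.

\subsection{The measures $\mu_k$ and generalized eigenvalues}

Following \cite{DK}, let
\[ P_{k,n}(\lambda)=\det T_n(z^{-k}(a-\lambda)). \]
If $P_{k,n}\not\equiv0$, let $\mu_{k,n}$ be the probability measure that gives
mass $1/n$ to each of its zeros and mass $1-\frac1n\deg P_{k,n}$ to $\infty$.
For $k=0$ this is \eqref{mu0n}.

\begin{theorem} \label{theorem2}
Assume {\rm(A)} or {\rm(B)}, and let $-q\le k\le p$.
\begin{enumerate}
\item[\rm(a)] For every $\lambda\in\C\setminus\Sigma$,
\begin{equation} \label{limsup}
 \limsup_{n\to\infty}\frac1n\log|P_{k,n}(\lambda)|=u_k(\lambda).
\end{equation}
The upper limit is a limit if $\lambda\notin\Gamma_k$ or $w(\lambda)=k$.
\item[\rm(b)] If $\Gamma_k$ has zero area, then $\mu_{k,n}\to\mu_k$ weakly on
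$\Cs$. This holds for every $a$ that is meromorphic in $\C\setminus\{0\}$,
provided that $k=0$ or $\gcd\{j\mid a_j\neq0\}=1$.
\item[\rm(c)] If the sequence $\mu_{0,n}$ converges weakly, then its limit is
$\mu_0$.
\item[\rm(d)] Suppose that, up to a set of zero area,
$\{\lambda\in\Gamma_0\setminus\Sigma\mid w(\lambda)\ne0\}$ lies in a connected
open set on which $u_0$ is harmonic. Then a subsequence of $\mu_{0,n}$ converges
weakly to $\mu_0$.
\end{enumerate}
\end{theorem}

Part (a) takes the place of the closed determinant formulas. It is a two-sided
form of Hadamard's theorem on the radii of meromorphy of a power series
\cite{Had}, and the proof follows his induction. We combine it with Baxter's
recursion \cite{Bax}, used as in the theorem of Nevai and Totik \cite{NT}. Other
relatives of Hadamard's theorem can be found in \cite{BLS}, and Toeplitz
determinants of meromorphic Laurent series are studied in \cite{Bul}. For
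Hessenberg matrices, $P_{0,n}$ is essentially the derivative of a Faber
polynomial, and statements of the type (a) and (d) go back to \cite{Ull,KS}. For
Laurent polynomials, the minimization in \eqref{defu} is the Ronkin function
formula used in \cite{WSW}.

\subsection{Widom's conjecture}

In case (B), Theorem \ref{theorem2} says that a limiting eigenvalue distribution,
if there is one, is canonical. It also says that a subsequence is canonically
distributed if $\{w\neq0\}$ is connected, for instance if $\Sigma$ is a Jordan
curve. It is natural to ask for convergence of the whole sequence, and this is
what Widom's conjecture predicts. The answer is negative. Let $\mathcal U$ be
the open subset of $C^\infty(\T)$ consisting of the symbols
\begin{equation} \label{defU}
 a(z)=z^{-1}+\sum_{j\in\Z}\eps_jz^j,\qquad
 \sum_{j\in\Z}(1+j^2)|\eps_j|<\frac1{10}.
\end{equation}
For these symbols $\sigma$ gives no mass to the disk $|\lambda|\le9/10$.

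\begin{theorem} \label{theorem3}
\begin{enumerate}
\item[\rm(a)] There is a symbol $a\in\mathcal U$ with $r_-=r_+=1$ such that, for
infinitely many $n$, zero is an eigenvalue of $T_n(a)$ of algebraic multiplicity
at least $n/14$.
\item[\rm(b)] For all $a$ in a dense $G_\delta$ subset of $\mathcal U$, we have
$r_-=r_+=1$ and the sequence $\mu_{0,n}$ has no weak limit.
\end{enumerate}
\end{theorem}

We do not know whether Theorem \ref{theorem2}(d) holds without its connectedness
assumption. We also do not treat block symbols, or symbols with $r_-=r_+=1$ that
are rougher than (B) allows.

\subsection{Overview of the rest of the paper}

Section \ref{section3} contains the basic properties of $h_k$ and $u_k$. The
three theorems are proved in sections \ref{section4}, \ref{section5} and
\ref{section6}. Section \ref{section7} has two examples.

The substitution $z\mapsto1/z$ transposes the matrices, exchanges $p$ and $q$,
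and replaces $u_k$ by $u_{-k}$ and $h_k$ by $-h_{1-k}$. We refer to it as the
symmetry.

\section{Preliminaries} \label{section3}

In this section and the next we assume (A).

\subsection{The functions $h_k$}

Call $t\in(t_-,t_+)$ regular if $a$ has no pole on the circle
$C_t=\{|z|={\rm e}^t\}$. For regular $t$ and $\lambda\in\Cs\setminus a(C_t)$ put
\[ \kappa(t,\lambda)=\big(\text{winding number of $a(C_t)$ around $\lambda$}\big)
 +\operatorname{sgn}(t)\,\#\{\text{poles between $\T$ and $C_t$}\}, \]
the winding number around $\infty$ being $0$. This is locally constant in
$\lambda$. By the argument principle, $\kappa(t,\lambda)-\kappa(s,\lambda)$ is
the number of solutions of $a(z)=\lambda$ in ${\rm e}^s<|z|<{\rm e}^t$, for
$s<t$. Hence the formula
\[ h_k(\lambda)=\inf\{t\mid\kappa(t,\lambda)\ge k\},\qquad\inf\emptyset=t_+, \]
agrees with \eqref{ordering} and defines $h_k$ on all of $\Cs$.

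\begin{proposition} \label{prop:h}
\begin{enumerate}
\item[\rm(a)] The maps $h_k:\Cs\to[t_-,t_+]$ are continuous, $h_k\le h_{k+1}$,
and $h_k\to t_\pm$ uniformly as $k\to\pm\infty$.
\item[\rm(b)] If $k>p$, then $h_k\equiv+\infty$. If $k\le p$, then
$h_k=+\infty$ at no more than two points. Likewise $h_k\equiv-\infty$ if
$k\le-q$, and $h_k=-\infty$ at no more than two points if $k>-q$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For fixed $\lambda$, the number $\kappa(t,\lambda)$ is defined for all $t$
outside a discrete set. For such $t$ we have $h_k(\lambda)<t$ if
$\kappa(t,\lambda)\ge k$, and $h_k(\lambda)>t$ otherwise. Both conditions are
stable under small changes of $\lambda$, so $h_k$ is continuous. They also give
the limits pointwise, and Dini's theorem makes the convergence uniform.

(b) By the symmetry it is enough to consider the value $+\infty$, and we may
assume $r_+=\infty$. If $p<\infty$, then $a$ is meromorphic at $\infty$. For
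large $t$, the number $\kappa(t,\lambda)$ is then $p$ minus the multiplicity of
$\infty$ as a solution of $a(z)=\lambda$, and the claim follows. If $p=\infty$,
then $a$ is not meromorphic at $\infty$. By Picard's theorem
$\kappa(t,\lambda)\to\infty$ as $t\to\infty$, for all but at most two $\lambda$.
\end{proof}

\subsection{The potentials $u_k$}

By Jensen's formula, $t\mapsto N(t,\lambda)$ is convex and has derivative
$\kappa(t,\lambda)$. So $N(t,\lambda)-kt$ decreases for $t<h_k(\lambda)$, is
constant between $h_k(\lambda)$ and $h_{k+1}(\lambda)$, and increases
afterwards. Integrating its derivative from $t=0$ gives
\begin{equation} \label{uformula}
 u_k=N(0,\cdot)-\sum_{j\le k}\max(h_j,0)-\sum_{j>k}\max(-h_j,0).
\end{equation}
Only finitely many terms are non-zero. In particular
\begin{equation} \label{udiff}
 u_{k+1}=u_k-h_{k+1},\qquad u_{k-1}=u_k+h_k
 \qquad\text{wherever $u_k$ is finite},
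\end{equation}
and $u_k(\lambda)=-\infty$ exactly when $h_k(\lambda)=+\infty$ or
$h_{k+1}(\lambda)=-\infty$.

\begin{proposition} \label{prop:u}
Let $-q\le k\le p$. Then $u_k$ is subharmonic on $\C$, the mass of
$\frac1{2\pi}\Delta u_k$ is at most one, and $\mu_k$ is supported on $\Gamma_k$.
If $k>-q$, then $h_k-U^{\mu_{k-1}-\mu_k}$ is constant almost everywhere.
\end{proposition}

\begin{proof}
Write $a=f/g$ with $f,g$ holomorphic in $\mathcal A$ and without common zeros.
By Jensen's formula for $g$, the function $N(t,\lambda)$ differs from the mean of
$\log|f-\lambda g|$ over $C_t$ by an affine function of $t$. Therefore
$N(\operatorname{Re}s,\lambda)-k\operatorname{Re}s$ is plurisubharmonic in
$(s,\lambda)$. Kiselman's minimum principle \cite{Kis} states that if a
plurisubharmonic function on the product of a vertical strip and $\C$ does not
depend on $\operatorname{Im}s$, then its infimum over $s$ is subharmonic or
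identically $-\infty$. Proposition \ref{prop:h}(b) excludes the second
possibility.

Since $u_k\le N(0,\cdot)=\log|\lambda|+\OO(1)$ at infinity, the mass is at most
one. Moreover $u_k(1/\eta)+\log|\eta|$ extends subharmonically to $\eta=0$, and
its Riesz measure is $\mu_k$ in the coordinate $\eta$. With \eqref{udiff} this
gives $\Delta h_k=2\pi(\mu_{k-1}-\mu_k)$ on the whole sphere, which is the last
assertion.

Let $\lambda_0\notin\Gamma_k$, and choose a regular $t$ with
$h_k(\lambda_0)<t<h_{k+1}(\lambda_0)$. Then $\lambda_0\notin a(C_t)$, and
$u_k=N(t,\cdot)-kt$ near $\lambda_0$. So $u_k$ is harmonic near $\lambda_0$ if
$\lambda_0$ is finite, and $u_k-\log|\lambda|$ is harmonic near $\lambda_0$ if
$\lambda_0=\infty$. Thus $\lambda_0$ is not in the support of $\mu_k$.
\end{proof}

\subsection{The size of $\Gamma_k$}

\begin{proposition} \label{prop:area}
Suppose that $k=0$ or $\gcd\{j\mid a_j\ne0\}=1$. Then $\Gamma_k$ differs from
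$\{h_k=t_+\}\cup\{h_{k+1}=t_-\}$ by a set of zero area.
\end{proposition}

\begin{proof}
If $a(z)=\tilde a(z^d)$, then $h_0,h_1,t_\pm$ are $1/d$ times the same quantities
for $\tilde a$. So we may assume that the greatest common divisor is $1$. The
set in the statement is contained in $\Gamma_k$. Any other point of $\Gamma_k$
is one of the countably many critical values of $a$, or is a point where two
distinct local inverses of $a$ have the same modulus. Countably many pairs of
local inverses, defined on disks, account for all such points.

If the moduli of such a pair agree on a set of positive area, then their
quotient is a constant $c\ne1$ with $|c|=1$. This gives $a(cz)=a(z)$ in
$\mathcal A$. Then $c^j=1$ whenever $a_j\ne0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{theorem1}} \label{section4}

The proof is a length--area computation in the annulus. Fix $t_-<s<t<t_+$ and
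put
\[ \phi_k=\max(s,\min(h_k,t)). \]
By Proposition \ref{prop:h} there are integers $K<L$ in $[-q,p]$ such that
$\phi_k\equiv s$ for $k\le K$ and $\phi_k\equiv t$ for $k>L$.

\begin{lemma} \label{lem:area}
Each $\phi_k$ is in $W^{1,r}(\Cs)$ for some $r>2$, and
\[ \sum_{k=K+1}^L\int|\nabla\phi_k|^2\dd^2\lambda=2\pi(t-s). \]
\end{lemma}

\begin{proof}
Work near a point $\lambda_0$, using the coordinate $1/\lambda$ if
$\lambda_0=\infty$. The solutions of $a(z)=\lambda$ in
${\rm e}^s\le|z|\le{\rm e}^t$ are among finitely many branches $z(\lambda)$, each
a convergent series in some power $(\lambda-\lambda_0)^{1/m}$. We can take $m=1$
for all but finitely many $\lambda_0$. The $\phi_k$ are obtained by truncating
the functions $\log|z(\lambda)|$ at $s$ and $t$, adding constants $s$ and $t$ to
the list, and sorting. So $\phi_k$ is continuous, and it is locally Lipschitz
outside a finite set. Near a point $\lambda_0$ of that set we have
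$|\nabla\phi_k|=\OO(|\lambda-\lambda_0|^{-1+1/m})$. This proves the first claim.

Almost everywhere, sorting only permutes the gradients. Hence
\[ \sum_k|\nabla\phi_k(\lambda)|^2
 =\sum_{a(z)=\lambda,\ s<\log|z|<t}\frac1{|za'(z)|^2}\qquad\text{a.e.} \]
The substitution $\lambda=a(z)$ turns the integral of this function into the
integral of $|z|^{-2}$ over ${\rm e}^s<|z|<{\rm e}^t$, which is $2\pi(t-s)$.
\end{proof}

\begin{lemma} \label{lem:pairing}
Let $\vec\nu$ be admissible and $g_k=U^{\nu_{k-1}-\nu_k}$. Then
\[ \sum_{k=K+1}^L\int\nabla g_k\cdot\nabla\phi_k\dd^2\lambda=2\pi(t-s). \]
\end{lemma}

\begin{proof}
For smooth $\phi$ on the sphere we have
$\int\nabla g_k\cdot\nabla\phi\dd^2\lambda=2\pi\int\phi\dd(\nu_k-\nu_{k-1})$.
Both sides are continuous in $\phi\in W^{1,r}$ when $r>2$, so the identity holds
for $\phi=\phi_k$. On $\Gamma_k$ we have $\phi_k=\phi_{k+1}$. The sum therefore
telescopes:
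\begin{align*}
 \sum_{k=K+1}^L\int\phi_k\dd(\nu_k-\nu_{k-1})
 &=\sum_{k=K+1}^L\Big(\int\phi_k\dd\nu_k-\int\phi_{k-1}\dd\nu_{k-1}\Big)\\
 &=\int\phi_{L+1}\dd\nu_L-\int\phi_K\dd\nu_K=t-s. \qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
(a) This is contained in Proposition \ref{prop:u}.

(b) If $u_k(\lambda)$ is finite, then \eqref{udiff} gives
$2u_k-u_{k-1}-u_{k+1}=h_{k+1}-h_k$ at $\lambda$, and the claim follows. If
$u_k(\lambda)=-\infty$, then $\lambda\in\Gamma_k$ and both sides are $-\infty$.

(c) By Proposition \ref{prop:u} we have $h_k\in W^{1,1}(\Cs)$ for $-q<k\le p$.
So almost everywhere $\nabla\phi_k$ equals $\nabla h_k$ on $\{s<h_k<t\}$ and
vanishes elsewhere. We integrate
\[ |\nabla g_k|^2=|\nabla(g_k-h_k)|^2+2\nabla g_k\cdot\nabla h_k-|\nabla h_k|^2 \]
over $\{s<h_k<t\}$ and sum over $k$. By the two lemmas,
\[ \sum_k\int_{s<h_k<t}|\nabla g_k|^2\dd^2\lambda
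 =2\pi(t-s)+\sum_k\int_{s<h_k<t}|\nabla(g_k-h_k)|^2\dd^2\lambda . \]
Let $(s,t)$ increase to $(t_-,t_+)\cap(-T,T)$. The part of $\{|h_k|<T\}$ that is
not reached lies in the level sets $\{h_k=t_\pm\}$, where $\nabla h_k=0$ almost
everywhere. Hence
\[ \frac1{4\pi}\sum_k\int_{|h_k|<T}|\nabla g_k|^2\dd^2\lambda-\frac{L_T}2
 =\frac1{4\pi}\sum_k\int_{|h_k|<T}|\nabla(g_k-h_k)|^2\dd^2\lambda . \]
Put $\tau_k=\nu_k-\mu_k$. Then $g_k-h_k$ equals $U^{\tau_{k-1}-\tau_k}$ up to a
constant, and $h_k$ is finite almost everywhere. Monotone convergence as
$T\to\infty$ gives \eqref{identity}.

Thus $\mathcal J(\vec\nu)\ge0=\mathcal J(\vec\mu)$. If $\mathcal J(\vec\nu)=0$,
then $\tau_k$ does not depend on $k$, so it is supported on
$\bigcap_{-q\le k\le p}\Gamma_k$. At a point of this intersection all $h_k$ with
$-q\le k\le p+1$ would be equal. By Proposition \ref{prop:h} this would force
$t_-=t_+$. So the intersection is empty, and $\vec\nu=\vec\mu$.
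\end{proof}

\section{Proof of Theorem \ref{theorem2}} \label{section5}

We assume (A) or (B), and use two classical results.

The first is the finite section theorem of Gohberg and Feldman with Szeg\H{o}'s
first limit theorem; see \cite{GF,BS}. Let $f$ be piecewise continuous, and
suppose that its curve, with the jumps filled in, avoids $0$ and has winding
number $0$. Then the inverses $T_n(f)^{-1}$ exist and are bounded for large $n$,
and
\begin{equation} \label{szego1}
 \lim_{n\to\infty}\frac1n\log|\det T_n(f)|
 =\frac1{2\pi}\int_0^{2\pi}\log|f({\rm e}^{{\rm i}\theta})|\dd\theta .
\end{equation}
The second is Szeg\H{o}'s extremal theorem. If $F$ is square integrable on a
circle centered at $0$, then the infimum of the normalized $L^2$ norms of $HF$,
over polynomials $H$ with $H(0)=1$, is the geometric mean of $|F|$.

Until the end of section \ref{section5.2} we fix $\lambda\in\C\setminus\Sigma$
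and drop it from the notation. We write $f=a-\lambda$ and
\[ D_n^k=\det T_n(z^{-k}f),\qquad
 \ell_k=\limsup_{n\to\infty}|D_n^k|^{1/n}<\infty,\qquad k\in\Z . \]
The relations \eqref{udiff} hold trivially in case (B) as well.

\subsection{The upper bound}

\begin{proposition} \label{prop:upper}
We have $\log\ell_k\le u_k$ for every $k\in\Z$.
\end{proposition}

\begin{proof}
By the symmetry and the continuity of $N$ in $t$, it suffices to prove
$\log\ell_k\le N(t,\lambda)-kt$ for $t=0$ and, in case (A), for regular $t>0$.
Put $R={\rm e}^t$. Let $Q(z)=\prod(1-z/b)$, the product being over the poles $b$
with $1<|b|<R$. Let $H$ be a polynomial multiple of $Q$ with $H(0)=1$, of degree
$d$ say.

The matrix $T_n(H)$ is lower triangular with unit diagonal. So
$X=T_n(H)T_n(z^{-k}f)$ has determinant $D_n^k$, and so has the matrix
$Y=(R^{i-j}X_{ij})$. For $i\ge d$ we have $X_{ij}=(Hf)_{i-j+k}$. The numbers
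$R^m(Hf)_m$ are the Fourier coefficients of $Hf$ on the circle $|z|=R$, because
$Hf$ has no poles between the two circles. Hence the rows of $Y$ with $i\ge d$
have Euclidean norm at most $R^{-k}\|Hf\|$, where $\|\cdot\|$ is the normalized
$L^2$ norm on $|z|=R$. The first $d$ rows have norms bounded independently of
$n$, since $R^{i-j}\le R^d$ there. By Hadamard's inequality,
$\ell_k\le R^{-k}\|Hf\|$.

The infimum of $\|Hf\|$ over $H$ is the geometric mean of $|Qf|$ on $|z|=R$. By
\eqref{defN} this is $\exp N(t,\lambda)$.
\end{proof}

\subsection{The lower bound} \label{section5.2}

The first lemma is due to Hadamard \cite{Had}. We include the short proof.

\begin{lemma} \label{lem:hadamard}
If $\ell_{k-1}\ell_{k+1}<\ell_k^2$, then $|D_n^k|^{1/n}\to\ell_k$.
\end{lemma}

\begin{proof}
Put $d_n=D_n^k/\ell_k^n$. The Desnanot--Jacobi identity
\[ D_{n+1}^kD_{n-1}^k=(D_n^k)^2-D_n^{k-1}D_n^{k+1} \]
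gives $|d_{n+1}d_{n-1}-d_n^2|\le\theta^n$ for some $\theta<1$ and all large $n$.
Choose $\eps>0$ with $\theta_1=\theta{\rm e}^{4\eps}<1$. For large $n$,
\begin{equation} \label{ratio}
 |d_n|\ge{\rm e}^{-2\eps n}\quad\Longrightarrow\quad
 \Big|\frac{d_{n+1}d_{n-1}}{d_n^2}-1\Big|\le\theta_1^n .
\end{equation}
The sequence $|d_n|{\rm e}^{\eps n}$ is unbounded. So there are arbitrarily large
$m$ with $|d_m|\ge{\rm e}^{-\eps m}$ and $|d_m|\ge{\rm e}^{-\eps}|d_{m-1}|$. Take
one for which \eqref{ratio} holds for all $n\ge m$ and
$\prod_{j\ge m}(1-\theta_1^j)\ge{\rm e}^{-\eps}$. Then $d_{m-1}\ne0$ by
\eqref{ratio}. By induction, for all $n\ge m$,
\[ |d_n|\ge{\rm e}^{-2\eps n},\qquad
 \Big|\frac{d_{n+1}}{d_n}\Big|\ge{\rm e}^{-\eps}\prod_{j=m}^n(1-\theta_1^j)
 \ge{\rm e}^{-2\eps}. \]
Now \eqref{ratio} shows that $d_{n+1}/d_n$ converges. Hence $|d_n|^{1/n}$
converges, necessarily to $1$.
\end{proof}

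\begin{lemma} \label{lem:Phi}
Suppose that $\ell_{k-1}\ell_{k+1}<\ell_k^2$ and
$\rho:=\ell_k/\ell_{k+1}\in(1,\infty]$. Then there is an analytic function
$\Phi$ in $|z|<\rho$ with $\Phi(0)=1$ and $(f\Phi)_j=0$ for all $j>k$.
\end{lemma}

\begin{proof}
Put $F=z^{-k}f$. By Lemma \ref{lem:hadamard}, $\det T_n(F)\ne0$ for large $n$.
For such $n$ there are unique polynomials $\Phi_n,\Psi_n$ of degree at most $n$
such that $\Phi_n(0)=1$, $\Psi_n$ is monic of degree $n$, and
\[ (F\Phi_n)_j=0\quad(1\le j\le n),\qquad(F\Psi_n)_j=0\quad(0\le j\le n-1). \]
Let $\alpha_n$ be the coefficient of $z^n$ in $\Phi_n$, and let
$\beta_n=\Psi_n(0)$. Then
\begin{equation} \label{baxter}
 \Phi_n=\Phi_{n-1}+\alpha_nz\Psi_{n-1},\qquad
 \Psi_n=z\Psi_{n-1}+\beta_n\Phi_{n-1}.
\end{equation}
Indeed, in each equation the difference $\Pi$ of the two sides has degree at most
$n-1$, vanishes at $0$, and satisfies $(F\Pi)_j=0$ for $1\le j\le n-1$. So
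$\Pi=0$, as $T_{n-1}(F)$ is invertible.

By Cramer's rule $|\alpha_n|=|D_n^{k+1}/D_n^k|$ and
$|\beta_n|=|D_n^{k-1}/D_n^k|$. Let $\ell_{k-1}/\ell_k<R<\rho$. By Lemma
\ref{lem:hadamard}, the series $\sum|\alpha_n|R^n$ and $\sum|\beta_n|R^{-n}$
converge. Let $M_n$ be the larger of the maxima of $|\Phi_n|$ and
$R^{-n}|\Psi_n|$ on $|z|=R$. By \eqref{baxter},
\[ M_n\le(1+|\alpha_n|R^n+|\beta_n|R^{-n})M_{n-1}, \]
so $M_n$ is bounded. The first equation in \eqref{baxter} now shows that
$\Phi_n$ converges uniformly on $|z|\le R$. Since $R$ can be arbitrarily close to
$\rho$, the limit $\Phi$ has the required properties.
\end{proof}

\begin{lemma} \label{lem:count}
If the hypotheses of Lemma \ref{lem:Phi} hold and $k\ge w$, then
$h_{k+1}\ge\log\rho$.
\end{lemma}

\begin{proof}
Write $\Phi=\sum c_jz^j$, and split $f=f^++f^-$ as we did for $a$. For $j>k$ and
$1<R<\rho$,
\[ (f^+\Phi)_j=-(f^-\Phi)_j=-\sum_{i<0}f_ic_{j-i}=\OO(R^{-j}). \]
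So $f^+\Phi$ is analytic in $|z|<\rho$, and $r_+\ge\rho>1$. In particular we are
in case (A).

The function $g=z^{-k}f\Phi$ has no Fourier coefficients of positive index, so it
is analytic in $1<|z|\le\infty$. Take a circle slightly larger than $\T$ on which
$\Phi\ne0$. The winding number of $g$ on it is at least $w-k$. Hence $g$ has at
most $k-w$ zeros outside this circle. Every zero of $f$ in $1<|z|<\rho$ is a
zero of $g$ of at least the same multiplicity. So $f$ has at most $k-w$ zeros
there, which means that $h_{k+1}\ge\log\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}{\rm(a)}]
For $k=w$ we have $u_w=N(0,\lambda)$, and \eqref{szego1} applied to $z^{-w}f$
gives \eqref{limsup} with a true limit. By the symmetry it remains to pass from
$k\ge w$ to $k+1$.

Assume $\log\ell_k=u_k$, and suppose that $\log\ell_{k+1}<u_{k+1}$. Then
$u_{k+1}$ is finite, and so is $u_k\ge u_{k+1}$. By Proposition \ref{prop:upper}
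and \eqref{udiff},
\[ \log(\ell_{k-1}\ell_{k+1})<u_{k-1}+u_{k+1}\le2u_k=\log\ell_k^2,\qquad
 \log\frac{\ell_k}{\ell_{k+1}}>h_{k+1}\ge0 . \]
This contradicts Lemma \ref{lem:count}. With Proposition \ref{prop:upper} we
conclude that $\log\ell_{k+1}=u_{k+1}$.

If $\lambda\notin\Gamma_k$, then $u_{k-1}+u_{k+1}<2u_k$, and the limit exists by
Lemma \ref{lem:hadamard}.
\end{proof}

\subsection{Convergence of the measures}

The functions $v_n=\frac1n\log|P_{k,n}|$ are subharmonic or identically
$-\infty$, and $v_n(\lambda)\le\log(\|a\|_\infty+|\lambda|)$. We use the
following facts about such sequences \cite[Theorem 4.1.9]{Hor}. Unless $v_n$
tends to $-\infty$ locally uniformly, it has a subsequence that converges in
$L^1_{\rm loc}$ to a subharmonic function. If $v_n$ converges to a subharmonic
function $v$ as distributions, then $\limsup v_n\le v$ everywhere, with equality
almost everywhere. Note also that $\Sigma$ has zero area.

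\begin{proof}[Proof of Theorem \ref{theorem2}{\rm(b)--(d)}]
(b) By part (a), $v_n\to u_k$ almost everywhere. So $P_{k,n}\not\equiv0$ for
large $n$, and $v_n\to u_k$ in $L^1_{\rm loc}$. Taking Laplacians, we find that
$\mu_{k,n}\to\mu_k$ vaguely on $\C$. All these measures have mass one on $\Cs$,
so the convergence is weak on $\Cs$. If $r_-=0$ and $r_+=\infty$, then $\Gamma_k$
has zero area by Propositions \ref{prop:area} and \ref{prop:h}(b).

(c) Let $\mu_{0,n}\to\nu$. The supports lie in a fixed disk and $\pm P_{0,n}$ is
monic. Hence $v_n$ converges as distributions to
$v(\lambda)=\int\log|\lambda-x|\dd\nu(x)$. Then $v=\limsup v_n=u_0$ almost
everywhere, and so $\nu=\mu_0$.

(d) Let $\Omega$ be the connected open set, and fix
$\lambda_0\in\Omega\setminus\Sigma$. Choose a subsequence along which
$v_n(\lambda_0)\to u_0(\lambda_0)$ and $v_n\to v$ in $L^1_{\rm loc}$. By part (a)
we have $v\le u_0$ almost everywhere, hence everywhere. Also
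$v(\lambda_0)\ge u_0(\lambda_0)$. The maximum principle gives $v=u_0$ in
$\Omega$. At almost every point outside $\Omega$ the limit in \eqref{limsup}
exists, so $v=u_0$ almost everywhere there as well. Taking Laplacians completes
the proof.
\end{proof}

\section{Proof of Theorem \ref{theorem3}} \label{section6}

The symbol will be built by repeated use of the following proposition. Its point
is that the fraction $1/14$ does not depend on $a$, although $\omega$ does.

\begin{proposition} \label{prop:perturb}
Let $a\in\mathcal U$ be a Laurent polynomial. There is an $\omega>1$ with the
following property. For every large multiple $n$ of $14$ there is a polynomial
\[ \delta(z)=\sum_{n/2\le j<n}\delta_jz^j,\qquad\sum_j|\delta_j|\le\omega^{-n}, \]
such that $0$ is an eigenvalue of $T_n(a+\delta)$ of algebraic multiplicity at
least $n/14$.
\end{proposition}

We first study the functions that describe the linear effect of $\delta$ on the
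determinant. Constants $C$ may depend on $a$ and $\omega$.

\subsection{The functions $Q_j$}

By \eqref{defU}, the functions $a$, $-za'$ and $z(za')'$ are within $1/10$ of
$z^{-1}$ on $\T$. So the tangent of $a(\T)$ turns monotonically through the angle
$-2\pi$. Thus $a(\T)$ is a convex analytic Jordan curve, traversed clockwise. Its
interior $G$ contains the disk $|\lambda|\le9/10$.

Let $\varphi$ map $G$ conformally onto the unit disk, with $\varphi(0)=0$. It is
analytic in a neighborhood of $\overline G$. At $\lambda\in\partial G$, compare
$-\log|\varphi|$ with the Green function of the supporting half-plane with pole
at $0$. This gives $|\varphi'(\lambda)|\le2/|\lambda|\le20/9$. So
$\beta=\varphi\circ a$ satisfies $|\beta|=1$ and $|\beta'|\le22/9<3$ on $\T$.

Define the Laurent polynomial $m(z,\zeta)=1+\sum_lm_l(\zeta)z^l$ by
\begin{equation} \label{defm}
 z\big(a(z)-a(\zeta)\big)=(1-z/\zeta)\,m(z,\zeta).
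\end{equation}
The term $\eps_jz^j$ of $a$ contributes $|j|$ monomials to $m-1$, each with
coefficient $\pm\eps_j$. So the absolute values of the coefficients of $m-1$ add
up to less than $1/10$.

For $\omega>1$, let $\mathcal W$ be the Banach algebra of Laurent series with
norm $\|\sum c_j\zeta^j\|=\sum|c_j|\omega^{|j|}$. We fix $\omega$ so close to $1$
that the following hold.
\begin{enumerate}
\item[(i)] $\sum_l\|m_l\|<1/10$.
\item[(ii)] On $\omega^{-2}\le|\zeta|\le\omega^2$, the function $a$ is univalent,
$\beta$ is analytic, and $\big|\log|\beta(\zeta)|\big|\le3\big|\log|\zeta|\big|$.
\item[(iii)] $a(\zeta)\in G$ for $1<|\zeta|\le\omega^2$.
\end{enumerate}

For $\lambda\in G$ the function $b_\lambda(z)=z(a(z)-\lambda)$ has no zeros on
$\T$ and has winding number zero. Let $b_\lambda=b_{\lambda,+}b_{\lambda,-}$ be
its Wiener--Hopf factorization, with
\[ b_{\lambda,+}(z)=\exp\sum_{l\ge1}(\log b_\lambda)_l\,z^l,\qquad
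 \gamma(\lambda):=b_{\lambda,-}(\infty)\ne0 . \]
The factor $b_{\lambda,+}$ is a polynomial whose zeros are the solutions of
$a(z)=\lambda$ in $1<|z|<\infty$. Both factors are analytic in $\lambda\in G$.
Define analytic functions $Q_j$ on $G$ by
\begin{equation} \label{defQ}
 b_{\lambda,+}(z)^{-2}=\sum_{j\ge0}Q_j(\lambda)z^j .
\end{equation}

\begin{lemma} \label{lem:Q}
Each $Q_j$ continues analytically across $\partial G$, and
\[ \|Q_j\circ a-(j+1)\zeta^{-j}\|\le\tfrac14(j+1)\omega^j,\qquad
 \max_{\overline G}|Q_j|\le\tfrac54(j+1). \]
\end{lemma}

\begin{proof}
Consider the Banach algebra of series $\sum_lf_l(\zeta)z^l$ with norm
$\sum_l\|f_l\|$. By (i), $\log m$ belongs to it and has norm at most
$\log(10/9)$. Let $m_+$ be the exponential of the part of $\log m$ with $l\ge1$.
Then
\[ m_+^{-2}=1+\sum_{l\ge1}\eta_l(\zeta)z^l,\qquad
 \sum_l\|\eta_l\|\le(10/9)^2-1<\tfrac14 . \]
For $1<|\zeta|<\omega$, equation \eqref{defm} gives
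$b_{a(\zeta),+}=(1-z/\zeta)m_+$. Hence
\[ Q_j(a(\zeta))=(j+1)\zeta^{-j}+\sum_{l=1}^j(j-l+1)\,\eta_l(\zeta)\,\zeta^{l-j}. \]
The right-hand side is analytic in $\omega^{-1}<|\zeta|<\omega$. The continuation
and the first estimate follow. The second follows by taking $|\zeta|=1$ and using
the maximum principle.
\end{proof}

\begin{lemma} \label{lem:expand}
Let $g$ be analytic on $\overline G$, with $g\circ a\in\mathcal W$. Then
\[ g=\sum_{j\ge0}c_jQ_j\quad\text{on }\overline G,\qquad\text{with }
 \sum_{j\ge0}(j+1)\omega^j|c_j|\le\tfrac43\|g\circ a\|. \]
\end{lemma}

\begin{proof}
Give sequences $c$ the norm $\sum(j+1)\omega^j|c_j|$. Let $P_-$ be the projection
of $\mathcal W$ onto the series with only non-positive powers. The map
$c\mapsto\sum(j+1)c_j\zeta^{-j}$ is an isometry onto $P_-\mathcal W$. By Lemma
\ref{lem:Q}, the map $c\mapsto P_-\sum c_jQ_j\circ a$ differs from it by an
operator of norm at most $1/4$. So there is a $c$ satisfying the stated bound for
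which $e=g-\sum c_jQ_j$ has $P_-(e\circ a)=0$.

Thus $e\circ a$ continues to an analytic function $\tilde e$ in $|\zeta|<\omega$
with $\tilde e(0)=0$. Suppose $\tilde e\not\equiv0$. Then $\tilde e$ takes a value
$y\notin\tilde e(\T)$ in the unit disk, and $\tilde e(\T)$ has positive winding
number around $y$. But $a(\T)$ runs clockwise around $G$, so this winding number
is minus the number of zeros of $e-y$ in $G$. This is a contradiction, and so
$e=0$.
\end{proof}

\begin{lemma} \label{lem:S}
For every large $M$ there is a linear map $S:\C^M\to\C^{7M}$ with
$\|Sy\|_1\le C\omega^{6M}\|y\|_1$ such that $c=Sy$ satisfies
\[ \sum_{j=0}^{7M-1}c_jQ_j(\lambda)
 =\sum_{i=0}^{M-1}y_i\varphi(\lambda)^i+\OO(\lambda^M)
 \qquad\text{as }\lambda\to0 . \]
\end{lemma}

\begin{proof}
Let $0\le i<M$. By (ii) we have $|\beta^i|\le\omega^{6M}$ on the circles
$|\zeta|=\omega^{\pm2}$. Cauchy's estimates give $\|\beta^i\|\le C\omega^{6M}$. By
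Lemma \ref{lem:expand},
\[ \varphi^i=\sum_jc_j^{(i)}Q_j,\qquad
 \sum_j(j+1)\omega^j|c_j^{(i)}|\le C\omega^{6M}. \]
By Lemma \ref{lem:Q}, the terms with $j\ge7M$ contribute at most $C\omega^{-M}$
on $G$. Drop them, and expand the truncated sums in powers of $\varphi$. The
first $M$ coefficients of these $M$ functions form a matrix whose entries differ
from those of the identity by at most $C\omega^{-M}$. For large $M$ it has an
inverse of norm at most $2$ on $\ell^1$. Let $S$ be this inverse followed by the
map $y\mapsto(\sum_iy_ic_j^{(i)})_{j<7M}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:perturb}}

Let $n=14M$ and $\mathcal K=\{\lambda\in G\mid|\varphi(\lambda)|\le\omega^{-7}\}$.
All estimates below are uniform for $\lambda\in\mathcal K$. For such $\lambda$,
the equation $a(z)=\lambda$ has no solution in $1\le|z|\le\omega^2$, by (ii). So
the Taylor coefficients $\xi_j$ of $1/(\gamma b_{\lambda,+})$ satisfy
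$|\xi_j|\le C\omega^{-2j}$.

Put $B=T_{n+1}(b_\lambda)$. By the finite section theorem and the compactness of
$\mathcal K$, we have $\|B^{-1}\|\le C$ for large $n$. Let $x=(x_0,\dots,x_n)$ be
the first column of $B^{-1}$. Since
$b_\lambda/(\gamma b_{\lambda,+})=1+\OO(1/z)$ at infinity, the infinite Toeplitz
matrix with symbol $b_\lambda$ maps $\xi$ to $(1,0,0,\dots)$. Truncating $\xi$
and applying $B^{-1}$, we obtain
\begin{equation} \label{xapprox}
 \sum_{j=0}^n|x_j-\xi_j|^2\le C\omega^{-4n}.
\end{equation}
As $B$ is a Toeplitz matrix, the last row of $B^{-1}$ is $(x_n,\dots,x_0)$.

For $c\in\C^{7M}$ with $\|c\|_1\le\omega^{-n}$, put
\[ \delta(z)=\sum_{j=0}^{7M-1}c_jz^{n-1-j},\qquad E=T_{n+1}(z\delta). \]
Then $\|E\|\le\omega^{-n}$, so $B+E$ is invertible for large $n$. Deleting the
first row and the last column of $B+E$ leaves $T_n(a+\delta-\lambda)$. Hence
\begin{equation} \label{defF}
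 F(c,\lambda):=\big((B+E)^{-1}\big)_{n,0}
 =(-1)^n\,\frac{\det T_n(a+\delta-\lambda)}{\det(B+E)} .
\end{equation}
The entry $E_{il}$ equals $c_j$ when $(n-i)+l=j$. The Neumann series therefore
gives
\[ F(c,\lambda)=x_n-\sum_{j=0}^{7M-1}c_j\sum_{l=0}^jx_lx_{j-l}+\OO(\omega^{-2n}). \]
By \eqref{xapprox} we have $x_n=\OO(\omega^{-2n})$. By \eqref{xapprox} and
\eqref{defQ}, the inner sum is $\gamma^{-2}Q_j+\OO(\omega^{-2n})$. Thus
\begin{equation} \label{defR}
 R(c,\lambda):=\gamma(\lambda)^2F(c,\lambda)+\sum_{j=0}^{7M-1}c_jQ_j(\lambda)
 =\OO(\omega^{-2n}),
\end{equation}
uniformly in $c$ and in $\lambda\in\mathcal K$.

The function $R$ is analytic in $\lambda$ and continuous in $c$. Let
$y(c)\in\C^M$ consist of the first $M$ coefficients of its expansion in powers of
$\varphi$. Cauchy's estimates on $|\varphi|=\omega^{-7}$ give
$\|y(c)\|_1\le C\omega^{7M-2n}$. So for large $M$,
\[ \|Sy(c)\|_1\le C\omega^{13M-2n}=C\omega^{-M}\omega^{-n}\le\omega^{-n}. \]
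By Brouwer's theorem, the map $c\mapsto Sy(c)$ has a fixed point in the ball
$\|c\|_1\le\omega^{-n}$. For this $c$, Lemma \ref{lem:S} and \eqref{defR} give
$F(c,\lambda)=\OO(\lambda^M)$ as $\lambda\to0$. By \eqref{defF}, the
characteristic polynomial of $T_n(a+\delta)$ has a zero of order at least
$M=n/14$ at $0$. \qed

\subsection{Construction of the symbols}

\begin{proof}[Proof of Theorem \ref{theorem3}]
(a) Start with $a^{(0)}=z^{-1}$ and $n_0=2$. Suppose that
$a^{(i-1)}\in\mathcal U$ is a Laurent polynomial whose exponents have modulus less
than $n_{i-1}$. First add ${\rm e}^{-\sqrt{d_i}}(z^{d_i}+z^{-d_i})$ with
$d_i>n_{i-1}$. Then add the polynomial $\delta$ given by Proposition
\ref{prop:perturb} for some $n=n_i>2d_i$. Call the result $a^{(i)}$. We take
first $d_i$ and then $n_i$ so large that each of the two increments, written as
$\sum c_jz^j$, satisfies
\[ \sum_j(1+|j|)^{i+2}|c_j|<2^{-i}/100 . \]
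Then all these symbols are in $\mathcal U$, and $a^{(i)}$ converges in
$C^\infty(\T)$ to some $a\in\mathcal U$.

The later increments involve only exponents of modulus greater than $n_i$. So
$T_{n_i}(a)=T_{n_i}(a^{(i)})$, and this matrix has the eigenvalue $0$ with
multiplicity at least $n_i/14$. Finally $a_{\pm d_i}={\rm e}^{-\sqrt{d_i}}$, so
the Fourier coefficients do not decay exponentially in either direction. Hence
$r_-=r_+=1$.

(b) Let $\mathcal V_i$ be the set of $a\in\mathcal U$ such that, for some $n>i$,
the matrix $T_n(a)$ has at least $n/14$ eigenvalues in $|\lambda|<1/2$. Let
$\mathcal V_i'$ be the set of $a\in\mathcal U$ such that
$\min(|a_d|,|a_{-d}|)>{\rm e}^{-\sqrt d}$ for some $d>i$. These sets are open.
They are dense, since Laurent polynomials are dense and the increments used in
(a), as well as their doubles, tend to zero in $C^\infty(\T)$. By Baire's theorem
their intersection is a dense $G_\delta$ in $\mathcal U$.

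A symbol in the intersection satisfies (B), and $\mu_{0,n}$ does not converge to
$\sigma=\mu_0$. By Theorem \ref{theorem2}(c), it does not converge at all.
\end{proof}

\section{Examples} \label{section7}

\subsection{Example 1}

We return to $a(z)={\rm e}^z/z$, for which $q=1$, $p=\infty$ and
$\mathcal A=\C\setminus\{0\}$. Two solutions of ${\rm e}^z=\lambda z$ with the
same modulus have the same real part. So they are equal or conjugate, and in both
cases $\lambda$ is real.

For $\lambda<0$ there is one real solution, and it has the smallest modulus. For
$0<\lambda<{\rm e}$ there is none. For $\lambda>{\rm e}$ there are two, and they
have the two smallest moduli. The other solutions come in conjugate pairs. Hence
$\Gamma_{-1}=\{\infty\}$, $\Gamma_0=[0,{\rm e}]$, and for $k\ge1$,
\[ \Gamma_k=\begin{cases}
 (-\infty,0]\cup\{\infty\}, & k\text{ odd},\\
 [0,\infty)\cup\{\infty\}, & k\text{ even}.
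 \end{cases} \]
Theorem \ref{theorem1} characterizes the infinite vector $\vec\mu$ on these
intervals. By Theorem \ref{theorem2}(b), $\mu_{k,n}\to\mu_k$ for every $k\ge-1$.

\subsection{Example 2}

The area condition in Theorem \ref{theorem2}(b) cannot be dropped in case (A)
either. We use the lemniscate, a familiar exceptional case for Faber polynomials
\cite{Ull,KS}. Let $a(z)=z^{-1}(1+z^2)^{1/2}$, so that $r_-=0$ and $r_+=1$ before
rescaling. The equation $a(z)=\lambda$ has one solution in the unit disk if
$|\lambda^2-1|>1$, of modulus $|\lambda^2-1|^{-1/2}$, and none otherwise. Thus
\[ \Gamma_0=\{|\lambda^2-1|\le1\},\qquad
 u_0(\lambda)=\tfrac12\max\big(\log|\lambda^2-1|,0\big), \]
and $\mu_0$ is the equilibrium measure of the lemniscate.

The matrices are of Hessenberg form, and so
\[ 1+\sum_{n\ge1}(-1)^nP_{0,n}(\lambda)z^n=\frac1{z(a(z)-\lambda)}
 =\frac{(1+z^2)^{1/2}+\lambda z}{1-(\lambda^2-1)z^2}. \]
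This gives $P_{0,2j+1}(\lambda)=-\lambda(\lambda^2-1)^j$. Along odd $n$ the
measures $\mu_{0,n}$ tend to $\frac12(\delta_{-1}+\delta_1)\ne\mu_0$. By Theorem
\ref{theorem2}(c), the full sequence has no limit.

\end{document}
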